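\documentclass{article}
\usepackage{geometry,amsmath,amssymb,amsthm,enumerate}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\D}{\mathbb D}
\newcommand{\Acal}{\mathcal A}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Fcal}{\mathcal F}
\newcommand{\Gcal}{\mathcal G}
\newcommand{\Lcal}{\mathcal L}
\newcommand{\Ncal}{\mathcal N}
\newcommand{\Ocal}{\mathcal O}
\newcommand{\Xcal}{\mathcal X}
\newcommand{\Ycal}{\mathcal Y}
\newcommand{\ov}{\overline}
\newcommand{\ac}{\widehat c}
\newcommand{\ach}{\widehat{\mathrm{ch}}}
\newcommand{\atd}{\widehat{\mathrm{td}}}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
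\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Quaternionic Shimura varieties, arithmetic intersections along subvarieties and the arithmetic Todd class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the arithmetic Chern roots of the cotangent bundle of a quaternionic Shimura variety over any totally real field. Our main result computes their squares along every subvariety, special or not, as exact combinations of logarithmic derivatives of Artin $L$-functions. This extends a formula of Freixas and Sankaran from the degree of the top arithmetic Todd class to the numerical class of the whole arithmetic Todd class. It also turns their comparison with Shimura curves into an equality of real numbers, valid in every dimension.
\end{abstract}

\tableofcontents

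\section{Introduction}

Our purpose is to pass from arithmetic Chern numbers to arithmetic Chern classes on the Shimura varieties of a quaternion algebra over a totally real field $F$.

On a curve there is only one number to compute, the arithmetic volume. It was found by Bost and K\"uhn \cite{Ku} for modular curves, by Kudla--Rapoport--Yang \cite{KRY} for Shimura curves over $\Q$, and by Yuan \cite{Yu2} over any $F$. Freixas and Sankaran \cite[Theorem 1.1]{FS} treated twisted Hilbert modular surfaces. For $F$ quadratic, and a totally indefinite division algebra whose discriminant is a product of split rational primes, they proved
\begin{equation}\label{eq:FS}
\frac{\widehat{\deg}\ \ac_1(\ov\Omega)\,\ac_2(\ov\Omega)}{\deg c_1(\Omega)^2}\equiv 1-2\gamma-4\log\pi+\frac{\zeta_F'(2)}{\zeta_F(2)}\quad\text{in }\R_N:=\R\Big/\sum_{p\mid N}\Q\log p .
\end{equation}
Here $\gamma$ is Euler's constant and $N$ contains the bad primes. Using the Jacquet--Langlands correspondence, they matched this ratio with the normalized volume of a Shimura curve modulo $\log|\Qb^\times|$ \cite[Theorem 1.2]{FS}. They conjectured the same invariance in all dimensions.

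These results, like the volume formulas of \cite{BBK,Ho,BH,Guo}, evaluate a class on the whole variety. The conjecture of Maillot--R\"ossler \cite{MR} predicts a relation in codimension two, and hence a formula along \emph{each} curve in the variety. Their proof, by the arithmetic fixed point formula, applies to abelian schemes with multiplication by an abelian extension of $\Q$, away from bad primes.

Here we let $F$ be any totally real field, of degree $d$, and $B$ any quaternion algebra over $F$ whose set $\Sigma$ of split real places has cardinality $r\geq1$. For a sufficiently small congruence subgroup $\Gamma$ of the norm one group $B^1$, we regard
\[
X^\circ=\Gamma\backslash\mathfrak H^\Sigma
\]
as a variety over $\Qb\subset\C$. If $B$ is a division algebra, put $X=X^\circ$ and $D=\emptyset$. Otherwise let $X$ be a smooth projective toroidal compactification, with boundary $D$. The differentials $dz_\sigma$ give a decomposition
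\[
\Omega_X(\log D)=\bigoplus_{\sigma\in\Sigma}\Lcal_\sigma .
\]
Fix a sufficiently divisible integer $N$, as in \S\ref{sec:models}. We metrize $\Lcal_\sigma$ by $\|dz_\sigma\|=4\pi\,\mathrm{Im}\,z_\sigma$ at the archimedean places, as in \cite{FS}, and by the smooth model at $p\nmid N$. At $p\mid N$ we use the metric which the Hodge--Tate sequence transports from the Tate module (Definition \ref{def:HT}). Arithmetic intersection numbers are divided by the degree of the field of definition.

Let $\mathfrak G$ be the Galois group of the normal closure of $F$, and write $L_N(s,\chi)$ for an Artin $L$-function without its Euler factors at $p\mid N$. For $\sigma,\tau\colon F\to\Qb$, set
\begin{equation}\label{eq:c}
c(\sigma,\tau)=(1-2\gamma-4\log2\pi)\,\delta_{\sigma\tau}+2\sum_{\chi}\Big(\frac1{|\mathfrak G|}\sum_{g\sigma=\tau}\ov{\chi(g)}\Big)\frac{L_N'(2,\chi)}{L_N(2,\chi)},
\end{equation}
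where $\chi$ runs over the irreducible characters of $\mathfrak G$. Our first main result is the following.

\begin{theorem}\label{thm:main}
Let $\sigma\in\Sigma$. For every curve $C\subset X$ not contained in $D$,
\begin{equation}\label{eq:curve}
\ov\Lcal_\sigma^{\,2}\cdot C=\sum_{\tau\in\Sigma}c(\sigma,\tau)\deg(\Lcal_\tau|_C)\quad\text{in }\R .
\end{equation}
More generally, let $Y\not\subset D$ be a subvariety of dimension $m\geq1$, and let $\ov M_1,\dots,\ov M_{m-1}$ be hermitian line bundles on $X$, the $\ov\Lcal_\tau$ being allowed. Then
\[
\ov\Lcal_\sigma^{\,2}\,\ov M_1\cdots\ov M_{m-1}\cdot Y=\sum_{\tau\in\Sigma}c(\sigma,\tau)\,\big(\Lcal_\tau M_1\cdots M_{m-1}\cdot Y\big).
\]
\end{theorem}

In particular, the left side of \eqref{eq:curve} depends only on the homology class of $C$. For $r\geq3$ this is a vanishing statement for heights against all homologically trivial $1$-cycles, which Chern numbers do not detect.

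The proof has three ingredients. Wronskians of theta functions show that $\ov\Lcal_\sigma$, with Hodge--Tate metrics at all $p\leq n$, is close to being nef. Since $\Lcal_\sigma^2=0$, an argument of Hodge index type then forces its square to become numerically proportional to $\Lcal_\sigma$ as $n\to\infty$. Finally, Dieudonn\'e theory shows that changing the metric at $p$ removes exactly one Euler factor.

The second main result concerns the Todd class. Put $\atd=\prod_\sigma x_\sigma/(e^{x_\sigma}-1)$ with $x_\sigma=\ac_1(\ov\Lcal_\sigma)$, and let $\mathrm{td}$ be its geometric counterpart.

\begin{theorem}\label{thm:todd}
\begin{enumerate}[(i)]
\item For all $B$ and $\Gamma$ as above,
\[
\frac1r\,\frac{\atd_{r+1}\cdot X}{\mathrm{td}_r\cdot X}=-\frac16\Big(1-2\gamma-4\log2\pi+\frac2d\,\frac{\zeta_{F,N}'(2)}{\zeta_{F,N}(2)}\Big)\quad\text{in }\R .
\]
\item Suppose that $B$ is a division algebra. Let $N_0$ be divisible by the primes at which $F$ or $B$ ramifies or $\Gamma$ is not maximal. On the smooth model of $X$ away from $N_0$,
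\[
\atd\equiv e^{-\ac_1(\ov\Omega)/2}\Big(1-\frac1{12}\,a\Big(\sum_{\sigma,\tau\in\Sigma}c(\sigma,\tau)\,c_1(\ov\Lcal_\tau)\Big)\Big),
\]
in the sense that the two sides have the same intersection number in $\R_{N_0}$ with every element of the Gillet--Soul\'e arithmetic Chow ring.
\end{enumerate}
\end{theorem}

The left side of (i) is $-\frac16\ac_1^{\,2}/c_1$ for $r=1$, and $-\frac16\ac_1\ac_2/c_1^2$ for $r=2$. So (i) and (ii) contain both theorems of \cite{FS}, and (i) proves their conjecture, with the normalizing factor $1/r$. We add some comments.

\begin{enumerate}
\item A comparison in $\R$ must specify metrics at the bad primes. With Hodge--Tate metrics, no dependence on $B$ or $\Gamma$ remains once $N$ is fixed. We do not compare these metrics with regular models at $p\mid N$, and we claim no integral Jacquet--Langlands correspondence for modular forms.
\item The only arithmetic volumes used as input are those over $\Q$. Yuan's formula is recovered in $\R_N$.
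\item Formula \eqref{eq:curve} also gives the hyperbolic arithmetic volume of non-arithmetic curves with a modular embedding, up to logarithms of primes; see Corollary \ref{cor:geodesic}.
\end{enumerate}

One would like these relations to hold in the arithmetic Chow groups themselves, and not only numerically. We do not prove this. It would imply $c_1(\Lcal_\sigma)^2=0$ in $\mathrm{CH}^2(X)_\Q$, a case of the Bloch--Beilinson conjectures which we cannot settle for general $F$.

\section{Quaternionic Shimura varieties and Hodge bundles}\label{sec:shimura}

We recall the family of abelian varieties over $X$ and its standard properties.

\paragraph{Notation:} Varieties are defined over $\Qb$, and $k$ is a number field of definition, enlarged when necessary. A \emph{curve in $X$} is never contained in $D$.

\subsection{The abelian scheme}
If $B$ is a division algebra, choose a CM quadratic extension $K$ of $F$ inside $B$. The reduced norm makes $B$ a hermitian plane $V$ over $K$ with $SU(V)=B^1$. It has signature $(1,1)$ at $\Sigma$ and is definite elsewhere. If $B=M_2(F)$, take instead $K=F$ and the symplectic plane $V=F^2$, and assume $\Gamma\subset SL_2(\Ocal_F)$.

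A $\Gamma$-stable $\Ocal_K$-lattice, equal to $\Ocal_F^2$ in the second case, makes $X^\circ$ finite \'etale over a component of a PEL moduli space. We obtain a polarized abelian scheme $A\to X^\circ$ of dimension $g=[K:\Q]$ with an action of $\Ocal_K$. It extends to a semi-abelian scheme over $X$, which is a torus over $D$.

\subsection{Hodge bundles}\label{sec:hodge}
Put $P=\omega_{A^\vee}$ and $Q=\Lie A$, so that $0\to P\to H_1^{dR}(A)\to Q\to0$ is exact. At archimedean places we give $P$ and $Q$ the Hodge metric. For $\phi\colon K\to\Qb$, the ranks of the eigenbundles $P_\phi$ and $Q_\phi$ add up to two. We call $\phi$ \emph{indefinite} if $\phi|_F\in\Sigma$, and \emph{definite} otherwise. The following hold at every archimedean place.

\begin{enumerate}[(H1)]
\item The bundle $\det P_\phi\otimes\det Q_\phi$ is trivial, with constant metric. The polarization identifies $P_{\bar\phi}\oplus Q_{\bar\phi}$ with $Q_\phi^\vee\oplus P_\phi^\vee$, isometrically up to one constant factor.
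\item If $\phi$ is definite, one of $P_\phi$, $P_{\bar\phi}$ is zero and the other is unitary flat of rank two.
\item If $\phi|_F=\sigma\in\Sigma$, the Kodaira--Spencer map gives $P_\phi\otimes Q_\phi^\vee\simeq\Lcal_\sigma$. It is an isometry for $\|dz_\sigma\|=2\,\mathrm{Im}\,z_\sigma$.
\end{enumerate}

In (H3) the Chern form of $P_\phi$ is semipositive and has square zero. Hence $c_1(P_\phi)^2=0$ in $H^4(X,\Q)$, by \cite{Mu2} when $D\neq\emptyset$. Since $\prod_\sigma\Lcal_\sigma$ has positive degree, the $\Lcal_\sigma$ are numerically independent.

\subsection{Integral models}\label{sec:models}
We require that $N$ be divisible by the discriminant of $K$ and by the degree of the polarization. We also require that $X$, $A$ and the Kodaira--Spencer isomorphism extend over a smooth projective $\Ocal_k[1/N]$-scheme $\Xcal$. Any sufficiently divisible $N$ will do.

Suppose that $p$ is unramified in $F$ and $B$, and that $\Gamma$ is maximal at $p$. Taking $K$ unramified and the lattice self-dual at $p$, we can then arrange that $p\nmid N$ \cite{Kot,Ra}.

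At $p\mid N$ we use only that, after an alteration of $X$, the scheme $A$ extends to a semi-abelian scheme over some projective model. Because $K$ acts on the character groups, its fibres are abelian varieties or tori. A toric fibre would make $V$ isotropic at every place, so there is none when $B$ is a division algebra.

\section{Arithmetic intersections and almost nef line bundles}

After fixing conventions, we prove the index theorem on which the argument rests.

\subsection{Conventions}
A \emph{hermitian line bundle} is a line bundle with smooth archimedean metrics, whose metrics at finite places come from a $\Q$-line bundle on a projective model. We allow the model to exist only after an alteration, and we freely replace varieties by alterations, using the projection formula.

We write $\sum_v$ for the sum over the places of $k$ with the weights of the absolute height. The height function of $\ov M$ is $h_{\ov M}$, and $[c]$ is a trivial bundle of constant height $c$. For two metrics on one bundle, put $\dist=\sum_v\sup\big|\log(\|\cdot\|_v/\|\cdot\|_v')\big|$.

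If $s$ is a rational section of $M_0$ on a variety $Y$ of dimension $m$, then
\begin{equation}\label{eq:induction}
\ov M_0\cdots\ov M_m\cdot Y=\ov M_1\cdots\ov M_m\cdot\mathrm{div}(s)-\sum_v\int_{Y_v}\log\|s\|\;c_1(\ov M_1)\cdots c_1(\ov M_m).
\end{equation}
At finite places, the measures record the degrees on the components of the special fibre. The formula extends to differences of continuous semipositive metrics \cite{Zh,CT}. It also extends to the logarithmically singular Hodge metrics, provided no component of $\mathrm{div}(s)$ lies in the boundary \cite[\S7]{BKK}.

We use two theorems. The first is due to Zhang \cite[Theorem 1.10]{Zh}: if $\ov M$ is semipositive and $M$ is ample, then
\begin{equation}\label{eq:zhang}
\inf_{Y(\Qb)}h_{\ov M}\ \leq\ \frac{\ov M^{m+1}\cdot Y}{(m+1)\,M^m\cdot Y}\ \leq\ \mathop{\mathrm{ess\,min}}_{Y(\Qb)}h_{\ov M}.
\end{equation}
The second is due to Yuan \cite[Theorem 2.2]{Yu1}: for arithmetically ample $\ov M_1,\ov M_2$ on a model of a surface, the arithmetic Euler characteristic for the sup norm, divided by $[k:\Q]$, satisfies
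\begin{equation}\label{eq:yuan}
\chi_{\sup}\big(t(\ov M_1-\ov M_2)\big)\geq\big(\ov M_1^{3}-3\ov M_1^{2}\ov M_2\big)\frac{t^3}6+o(t^3).
\end{equation}

\subsection{An asymptotic index theorem}

\begin{proposition}\label{prop:index}
Let $S$ be a smooth projective surface, and let $E$ be a nef line bundle on $S$ with $E^2=0$, not numerically trivial. Let $\ov H$ be arithmetically ample, and let $\ov E_0$ be a hermitian structure on $E$. For large $n$, let $\ov E_n$ be a continuous adelic metric on $E$ such that
\begin{enumerate}[(a)]
\item $\ov E_n+\frac1n\ov H$ is semipositive;
\item $\dist(\ov E_n,\ov E_0)=O(\log n)$;
\item $h_{\ov E_0}+\frac1nh_{\ov H}\geq-O(\log n)$ uniformly on $S(\Qb)$.
\end{enumerate}
Then $\ov E_n^{\,3}\to0$. Moreover, $\ov E_n^{\,2}\,\ov U\to0$ for every hermitian line bundle $\ov U$ with $E\cdot U=0$.
\end{proposition}

\begin{proof}
By (a), $\ov E_n$ is a difference of semipositive bundles with fixed underlying classes. So the measures in \eqref{eq:induction} have bounded total variation. By (b), every triple product of copies of $\ov E_n$ and of fixed hermitian bundles is therefore $O(\log n)$.

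By (b) and (c), there is a constant $c$ such that
\[
\ov M_n:=\ov E_n+\tfrac1n\ov H+[c\log n]
\]
has nonnegative height function. Its essential minimum is $O(\log n)$, since $S$ has a Zariski dense set of points of bounded height. As $M_n^2=O(1/n)$, the inequalities \eqref{eq:zhang} give $\ov M_n^3=O(\epsilon_n)$, where $\epsilon_n=\log n/n$. They also give $\ov M_n^2\cdot C\geq0$ for every curve $C$. Expanding, and using (b) and $E\cdot U=0$, we find
\begin{equation}\label{eq:estimates}
\ov E_n^{\,3}=O(\epsilon_n),\quad
\ov M_n^2\ov H=O(\log n),\quad
\ov M_n^2\ov E_0=O(\epsilon_n),\quad
\ov M_n^2\ov U=\ov E_n^{\,2}\ov U+O(\epsilon_n).
\end{equation}

Since $E\cdot H>0$, we can fix a positive integer $e$ with $U^2+2e\,E\cdot H>0$. Put
\[
\ov\Delta_j=j^2\ov E_0+j\ov U+e\ov H .
\]
For large $j$ we have $\Delta_j^2\geq1$ and $\Delta_j\cdot H>0$, so $h^0(t\Delta_j)\geq t^2/4$ for large $t$. Write $\ov\Delta_j$ as a difference of two combinations of fixed arithmetically ample bundles, with nonnegative coefficients of size $O(j^2)$. Then \eqref{eq:yuan} gives $\chi_{\sup}(t\ov\Delta_j)\geq-O(j^6)t^3$ for large divisible $t$.

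By Minkowski's theorem, a multiple of $\ov\Delta_j+[c'j^6]$ has a nonzero section of norm at most one at all places, with $c'$ independent of $j$. Formula \eqref{eq:induction} and the estimates \eqref{eq:estimates} now yield
\[
0\leq\ov M_n^2\big(\ov\Delta_j+[c'j^6]\big)=j\,\ov E_n^{\,2}\ov U+O\big(j^2\epsilon_n+\log n+j^6/n\big).
\]
Taking $j=\lfloor n^{1/6}\rfloor$ gives $\ov E_n^{\,2}\ov U\geq-O(n^{-1/6}\log n)$. The same holds for $-\ov U$.
\end{proof}

\section{Hodge--Tate metrics}\label{sec:HT}

In this section we define the metrics at bad primes and measure how far they are from those of an integral model. Hodge--Tate lattices are familiar from the theory of $p$-adic modular forms; see for instance \cite{PS}. The appearance of Euler factors is a counterpart, on curves, of Colmez's computation of $p$-adic periods at CM points \cite{Co}.

\subsection{Definition}
Fix a prime $p$ and an embedding $\Qb\to\C_p$. For $x\in X^\circ(\C_p)$ there is the Hodge--Tate sequence
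\[
0\longrightarrow Q_x(1)\xrightarrow{\ \beta\ }T_pA_x\otimes\C_p\xrightarrow{\ \alpha\ }P_x\longrightarrow0 .
\]
Here $\alpha$ regards a vector as a map $A_x^\vee[p^\infty]\to\mu_{p^\infty}$ and pulls back the invariant differential. The map $\beta$ is the transpose of the map $\alpha$ for $A_x^\vee$. We fix a basis of $\Z_p(1)$ and suppress Tate twists.

\begin{definition}\label{def:HT}
An $\Ocal_{\C_p}$-lattice $\Lambda\subset T_pA_x\otimes\C_p$ defines norms on $P_x$ and $Q_x$ with unit balls
\[
P^+=\alpha(\Lambda),\qquad Q^+=(\zeta_p-1)\,\beta^{-1}(\Lambda).
\]
The \emph{Hodge--Tate metrics} are those of $\Lambda=\bigoplus\Lambda_\phi$, where $\Lambda_\phi$ is the intersection of $T_pA_x\otimes\Ocal_{\C_p}$ with the $\phi$-eigenspace. We metrize $\Lcal_\sigma$ through (H3), for a fixed extension $\phi$ of $\sigma$.
\end{definition}

\subsection{Dieudonn\'e modules}
Let $\Ycal$ be an integral projective flat scheme over the valuation ring $\Qb\cap\Ocal_{\C_p}$. Let $\Acal\to\Ycal$ be a generically abelian and polarized semi-abelian scheme, whose fibres are abelian varieties or tori. Denote by $\Ycal^+$ the normalization of $\Ycal$ in an algebraic closure of its function field, and by $T$ the Tate module at the generic point of $\Ycal^+$.

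The group $\Acal[p^\infty]$ extends from the abelian locus to a $p$-divisible group $G$ over $\Ycal^+$, with $\Lie G=Q$ and $\omega_{G^\vee}=P$ after $p$-adic completion. Indeed, the local rings of $\Ycal^+$ are strictly henselian. Near a toric fibre, $\Acal[p^j]$ therefore contains $\mu_{p^j}^g$ as an open and closed subgroup. On the abelian locus the quotient is \'etale, and the extension splits because generic torsion points extend to sections. We prolong it as $\mu_{p^j}^g\times(\Z/p^j)^g$. Maps of such groups that respect the first factor are given by constant matrices, so the prolongations glue and are functorial.

Let $R$ be the $p$-adic completion of the ring of $\Ycal^+$ over an affine open of $\Ycal$. It is perfectoid \cite[Lemma 3.10]{BMS} and has no $p$-torsion. With $\varepsilon=(1,\zeta_p,\dots)\in R^\flat$, put
\[
\A=W(R^\flat),\qquad\nu=[\varepsilon^{1/p}]-1,\qquad\xi=\varphi(\nu)/\nu .
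\]
Then $\A/\xi=R$, the image of $\nu$ in $R$ is $\zeta_p-1$, and $\xi\equiv p\pmod\nu$.

We use covariant Dieudonn\'e theory in the following form; see \cite{Lau} and \cite[Theorem 17.5.2]{SW}, where the module considered is our $\varphi^*\D$. It attaches to $G$ a projective $\A$-module $\D$, of rank the height of $G$, with inclusions $\xi\varphi^*\D\subset\D\subset\varphi^*\D$ and identifications
\[
\varphi^*\D/\D=\Lie G,\qquad\D/\xi\varphi^*\D=\omega_{G^\vee}.
\]
These are functorial in $G$ and $R$. One has $\D(\Q_p/\Z_p)=\A$ and $\D(\mu_{p^\infty})=\nu^{-1}\A\otimes\Z_p(1)$. In particular, there is an exact sequence
\begin{equation}\label{eq:integralHT}
0\longrightarrow Q\xrightarrow{\ \xi\ }\D/\xi\longrightarrow P\longrightarrow0 .
\end{equation}

The homomorphisms $\Q_p/\Z_p\to G$ and $G\to\mu_{p^\infty}$ induce maps
\begin{equation}\label{eq:sandwich}
T\otimes\A\longrightarrow\D\longrightarrow\nu^{-1}T\otimes\A
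\end{equation}
whose composite is the inclusion. The ranks agree, so both maps are injective. By functoriality, and up to constant units, $T\to\D/\xi\to P$ is $\alpha$ and $Q\to\D/\xi\to(\zeta_p-1)^{-1}T\otimes R$ is $(\zeta_p-1)^{-1}\beta$.

\begin{lemma}\label{lem:HT}
After an alteration, the Hodge--Tate metrics come from vector bundles $P_\phi^+$ and $Q_\phi^+$ on a projective model. On its special fibre, $P_\phi^+$ is globally generated and $\det P_\phi^+\otimes\det Q_\phi^+$ is trivial. If $p$ is unramified in $K$, then $(\zeta_p-1)P_\phi\subset P_\phi^+\subset P_\phi$.
\end{lemma}

\begin{proof}
By \eqref{eq:sandwich}, the image of $\Lambda_\phi\otimes R\to P_\phi$ contains $p^jP_\phi$ for some $j$. It contains $(\zeta_p-1)P_\phi$ in the unramified case, where $\Lambda=T\otimes\Ocal_{\C_p}$. So it is the completion of a finitely generated subsheaf, defined on a finite cover of $\Ycal$.

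After a blow-up in the special fibre, the image is locally free, and then so is the kernel. By \eqref{eq:integralHT}, the kernel is a submodule of $Q_\phi$ containing some $p^jQ_\phi$, so it is algebraic too. These two bundles specialize to the lattices of Definition \ref{def:HT}. The remaining claims follow by reducing $0\to Q_\phi^+\to\Lambda_\phi\otimes R\to P_\phi^+\to0$ modulo $p$.
\end{proof}

The same construction applies to any lattice $\Lambda\subset T\otimes\Ocal_{\C_p}$.

Now put $\Gcal=\D/(T\otimes\A)$. By \eqref{eq:sandwich} it is killed by $\nu$, whence the key identity
\[
\Fcal:=\Gcal/\xi=\Gcal/p .
\]
These modules glue to a sheaf on $\Ycal^+\otimes\mathbb F_p$. The inclusion $\D\subset\varphi^*\D$ is the identity on $T\otimes\A$, so $0\to\Gcal\to\varphi^*\Gcal\to Q\to0$ is exact. As $Q$ has no $p$-torsion, we may reduce modulo $p$. Restricting scalars along the automorphism $\varphi$ of $R^\flat$ then gives an exact sequence
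\begin{equation}\label{eq:frobenius}
0\longrightarrow\varphi_*\Fcal\longrightarrow\Fcal\longrightarrow\varphi_*(Q/p)\longrightarrow0,
\end{equation}
where $\varphi$ now denotes the absolute Frobenius of $\Ycal^+\otimes\mathbb F_p$.

\subsection{The Euler factor}
Suppose that $\Ycal$ has relative dimension one. Consider sheaves $\Ncal$ on $\Ycal^+$ that are killed by a power of $p$ and are locally cokernels of square matrices. Such a matrix is injective. So $\Ncal$ descends to a perfect complex on a finite cover of $\Ycal$, supported in the special fibre.

Let $\chi(\Ncal)$ be the degree of its localized Chern character $\mathrm{ch}_2$ \cite[\S\S18.1, 20.1]{Fu}. We divide by the degree of the cover, and normalize so that $\chi(\Ecal/p)$ is the generic degree of a vector bundle $\Ecal$. Then $\chi$ is additive in exact sequences and invariant under alterations. For a vector bundle $\Ecal$ on an effective vertical Cartier divisor $W$,
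\begin{equation}\label{eq:chi}
\chi(\Ecal)=\deg_W(\det\Ecal)-\tfrac12\,\mathrm{rk}(\Ecal)\,W^2 .
\end{equation}

\begin{lemma}\label{lem:scaling}
If $\Ncal$ is killed by $p$ and its Fitting ideals are invertible, then $\varphi_*\Ncal$ is again of the above type, and $\chi(\varphi_*\Ncal)=p^{-2}\chi(\Ncal)$.
\end{lemma}

\begin{proof}
Locally $\Ncal\simeq\bigoplus\Ocal/I_j$, for globally defined invertible ideals $I_1\supset I_2\supset\cdots$. Thus locally $\varphi_*\Ncal\simeq\bigoplus\Ocal/I_j^{1/p}$, which proves the first claim.

The filtration by the $I_j\Ncal$ reduces the second claim to a vector bundle $\Ecal$ on a divisor $W$ contained in $\mathrm{div}(p)$. On $\Ycal^+$ we can write $W=pW'$. Then $\varphi_*\Ecal$ is a vector bundle on $W'$ whose Frobenius pull-back is $\Ecal|_{W'}$. Both terms of \eqref{eq:chi} are therefore divided by $p^2$.
\end{proof}

We return to a projective curve $C$ over $\Qb$ carrying such a family. For each choice of metrics at the finite places, put
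\[
b(C)=\ach_2(\ov P\oplus\ov Q)\cdot C,\qquad b_\phi(C)=\ach_2(\ov P_\phi\oplus\ov Q_\phi)\cdot C .
\]
In the split case these are sums of self-intersections of line bundles, up to finite contributions, and so they make sense for the singular Hodge metrics. The bundles have degree zero, so multiplying the metric by a constant at one place changes neither number.

\begin{proposition}\label{prop:euler}
Replace the metrics given by $\Acal$ by the metrics of Definition \ref{def:HT}, at all places above $p$.
\begin{enumerate}[(i)]
\item The new value of $b(C)$ does not depend on the lattice $\Lambda\subset T\otimes\C_p$, and that of $b_\phi(C)$ does not depend on $\Lambda_\phi$.
\item The number $b(C)$ increases by $\dfrac{\log p}{p^2-1}\deg P$.
\item If $p$ is unramified in $K$, then $b_\phi(C)$ increases by the average of
\[
\sum_{m\geq1}\frac{\log p}{p^{2m}}\deg P_{\Fr^m\circ\phi}
\]
over the arithmetic Frobenius elements $\Fr$ at $p$.
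\end{enumerate}
\end{proposition}

\begin{proof}
Work at one embedding into $\C_p$, and scale so that $\Lambda\subset T\otimes\Ocal_{\C_p}$. By additivity of the Chern character and \eqref{eq:integralHT}, this embedding contributes to the change in $b$ the amount
\[
-\big(\chi(P/P^+)+\chi(Q/Q^+)\big)\log p=-\chi\big((\D/\xi)/(\Lambda\otimes R)\big)\log p=-\chi(\Fcal)\log p .
\]
The last equality holds because $\chi$ vanishes on the constant sheaf attached to $(T\otimes\Ocal_{\C_p})/\Lambda$, by \eqref{eq:chi}. This proves (i) for $b$. Varying a single summand $\Lambda_\phi$ proves it for $b_\phi$.

After a blow-up we may apply Lemma \ref{lem:scaling} to \eqref{eq:frobenius}. This gives $\chi(\Fcal)=p^{-2}(\chi(\Fcal)+\deg Q)$. Since $\deg Q=-\deg P$, we obtain (ii).

In the unramified case, \eqref{eq:frobenius} splits into eigenspaces, and $(\varphi_*\Ncal)_\phi=\varphi_*(\Ncal_{\Fr\circ\phi})$. Hence
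\[
\chi(\Fcal_\phi)=p^{-2}\big(\chi(\Fcal_{\Fr\circ\phi})-\deg P_{\Fr\circ\phi}\big).
\]
Iterating, and averaging over the embeddings of $k$ in $\C_p$, gives (iii).
\end{proof}

\section{Wronskians and positivity of Hodge bundles}

We now establish the positivity needed in Proposition \ref{prop:index}. The argument is in the spirit of Bost's slope method \cite{Bo}, with a Wronskian in place of a zero estimate.

\subsection{Tangent lines of abelian varieties}
Let $k'$ be a number field, or the function field of a curve over $\ov{\mathbb F}_p$. Let $J$ be an abelian variety over $\ov{k'}$, with a symmetric, rigidified, very ample bundle $\Theta$ carrying its canonical metrics. Norm $\Lie J$ by the semi-abelian model at finite places, and by the Riemann form of $\Theta$ at infinite places. For nonzero $\theta\in H^0(J,\Theta)$ and $\partial\in\Lie J$, put
\[
h(\theta)=\sum_v\log\sup\|\theta\|_v,\qquad h(\partial)=\sum_v\log\|\partial\|_v .
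\]

\begin{lemma}\label{lem:wronskian}
Let $n=m^2\geq4$. In characteristic $p$, assume that $n<p$ and $p\nmid h^0(\Theta)$. Then
\[
h(\partial)\geq-\frac{2h(\theta)}{n-1}-c\log n,
\]
where $c$ is an absolute constant, equal to zero for function fields.
\end{lemma}

\begin{proof}
Put $M=[m]^*\Theta\simeq\Theta^{\otimes n}$, and regard $\partial$ as an invariant vector field. For sections $s_i$ of $M$, the Wronskian
\[
W(s_0,\dots,s_{n-1})=\det\big(\partial^j(s_i/e)\big)_{0\leq i,j<n}\;e^{\otimes n}\ \in H^0(J,M^{\otimes n})
\]
does not depend on the local frame $e$. It is not identically zero. Indeed, some ratio $f$ of two sections of $\Theta$ has $\partial f\neq0$, and the Wronskian of $1,f,\dots,f^{n-1}$ is $(\partial f)^{\binom n2}\prod_{j<n}j!$.

The theta group of $M$ acts irreducibly on $H^0(J,M)$ \cite[\S1]{Mu1}, and its elements of finite order are isometries at every place. The translates of $[m]^*\theta$ by these elements therefore span. By multilinearity, we can choose the $s_i$ among them with $W\neq0$. Each $s_i$ then has the same sup norms as $\theta$.

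Choose a torsion point $x$ with $W(x)\neq0$. At a finite place, the coset of the formal group through $x$ is an open unit polydisc. On it $M$ has a frame of constant norm, by Raynaud's uniformization. Cauchy's inequality gives
\[
\|W(x)\|_v\leq\|\partial\|_v^{\binom n2}\,\big(\sup\|\theta\|_v\big)^n .
\]
At an infinite place, scale $\partial$ to norm one. Along $z\mapsto x+\exp(z\partial)$, the bundle $M$ has a holomorphic frame of norm $e^{-\pi n|z|^2/2}$. Cauchy's inequality on $|z|=n^{-1/2}$ gives the same bound, with an extra factor
\[
n!\prod_{j<n}\big(j!\,n^{j/2}e^{\pi/2}\big)=e^{O(n^2\log n)}.
\]
Since $x$ has canonical height zero, $\sum_v\log\|W(x)\|_v=0$. The lemma follows.
\end{proof}

\subsection{Uniformity in the family}
Suppose that $P_\phi\neq0$. Let $Z=\mathbb P(P_\phi)$ be the bundle of quotient lines, and put $E=\Ocal(1)$. For indefinite $\phi$, this means $Z=X$ and $E=P_\phi$.

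\begin{proposition}\label{prop:almostnef}
Fix a hermitian structure $\ov E_0$ on $E$. There is an arithmetically ample $\ov H$ on $Z$ such that, for large $n$:
\begin{enumerate}[(i)]
\item $h_{\ov E_0}+\frac1nh_{\ov H}\geq-O(\log n)$ on $Z(\Qb)$;
\item $E+\frac1nH$ is nef on the fibres of characteristic $p>n$ of the model $\mathbb P(P_\phi)\to\Xcal$.
\end{enumerate}
\end{proposition}

\begin{proof}
On each component of the boundary of $\Xcal$, the bundle $P_\phi$ is torsion, so there is nothing to prove there. A point of $Z$ above an interior point $x$ is a line in $\Lie A_x^\vee$, spanned by some $\partial$. Its $E$-height equals $h(\partial)$ in the function field case. In the number field case it is at least $h(\partial)-O(1)$, because the Hodge norm on $P_\phi$ is bounded below by a smooth norm.

Fix a symmetric, rigidified, relatively very ample $\Theta$ on $A^\vee$. We will apply Lemma \ref{lem:wronskian} with the largest square not exceeding $n$. After replacing $\ov H$ by a multiple, it then suffices to find on each $A_x^\vee$ a section with $h(\theta)\leq c\,h(x)+c$. Here $h$ is an ample height on $\Xcal$, the constant must be independent of $x$ and $p$, and the additive constant must be absent for function fields.

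Cover the interior of $\Xcal$ by finitely many affine opens, each the non-vanishing locus of a section of an ample bundle, on which the direct image of $\Theta$ has a basis $(\theta_i)$. The sections $[2]^*\theta_j$ of $\Theta^{\otimes4}$ have no common zero. So for some $e$,
\[
\theta_i^{e}=\sum_jR_{ij}(\theta)\,[2]^*\theta_j,
\]
where the $R_{ij}$ are forms of degree $e-4$ whose coefficients are regular functions of $x$.

Let $\rho_v$ be the maximum of $1$ and the absolute values of these coefficients, and put $\lambda_v(y)=\log\max_i\|\theta_i(y)\|_v$. Then $4\lambda_v(y)\leq\lambda_v(2y)+\log\rho_v$, up to a fixed constant at infinite places. Hence $3\sup\lambda_v\leq\log\rho_v$, up to the same constant. Summing over $v$ bounds $3h(\theta_0)$ by the height of the coefficients, which gives the required estimate.
\end{proof}

\section{Arithmetic intersection numbers along subvarieties}

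This section proves Theorem \ref{thm:main}. Until \S\ref{sec:conclusion}, all archimedean metrics are the Hodge metrics of \S\ref{sec:hodge}.

\subsection{The trivial character}
Up to a rational multiple of $\log2$, the next formula is due to K\"ohler \cite{Ko} and Maillot--R\"ossler \cite{MR}. To make it exact we use van der Geer's theta bundle argument \cite{vdG}, as suggested in \cite{Ko}.

\begin{proposition}\label{prop:trivial}
Let $\Acal$ be a polarized abelian scheme of even relative dimension $g$ over a regular projective arithmetic surface with generic fibre $C$. For the metrics given by $\Acal$,
\[
b(C)=-\Big(\frac{\zeta'(-1)}{\zeta(-1)}+\frac12\Big)\deg P .
\]
\end{proposition}

\begin{proof}
By Proposition \ref{prop:euler}(i) and (ii), both sides are invariant under isogenies compatible with the polarizations. After an alteration, we may thus assume that $\pi\colon\Acal\to\Ycal$ carries a symmetric rigidified bundle $\Theta$ defining a principal polarization. Give $\Theta$ its canonical metric. From $[2]^*\ov\Theta=\ov\Theta^{\otimes4}$ and $\pi_*[2]^*=4^g\pi_*$, we get $\pi_*\ach(\ov\Theta)=1$. The arithmetic Riemann--Roch theorem \cite{GRS} becomes
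\begin{equation}\label{eq:GRR}
\ach(\pi_*\ov\Theta)=\atd(\ov Q)+a(\eta).
\end{equation}
Here $\eta$ is a linear combination of a characteristic form of $\ov Q$ and the analytic torsion form of \cite{BK}. The class of the latter depends only on the metrics on $\Theta$ and on the fibres, so we may compute it with the K\"ahler fibration defined by $c_1(\ov\Theta)$.

We claim that $\eta$ comes from an $Sp_{2g}(\R)$-invariant form on the Siegel space. On the universal covers of the fibres, the superconnection and the number operator are invariant under $Sp_{2g}(\R)$ and under the Heisenberg group. The heat kernel on a fibre is the sum of the translates of the heat kernel on its cover by the periods $\lambda$. By the Heisenberg commutation rule, the pointwise supertrace of the term $\lambda$ at $x$ is its value at $0$ times $e^{\pm2\pi i\langle\lambda,x\rangle}$. It integrates to zero over the fibre unless $\lambda=0$. The remaining term is invariant, and the claim follows.

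Thus $\eta$ is constant in degree $0$, and a constant multiple of $c_1(\ov Q)$ in degree $(1,1)$. As $\pi_*\Theta$ is a line bundle, $\ach_2=\frac12\ach_1^2$ on the left of \eqref{eq:GRR}. Now $\mathrm{td}_2-\frac12\mathrm{td}_1^2=-\frac1{12}\mathrm{ch}_2$, and $\ov P$ is dual to $\ov Q$ up to an absolute constant. We obtain $b(C)=c_g\deg P$, with $c_g$ depending only on $g$.

To find $c_g$, take the $g/2$-th power of the abelian surface of \S\ref{sec:shimura} over a Shimura curve with $F=\Q$. For that surface, (H1) and (H3) give $b\equiv\frac12\ov\Lcal^{\,2}$ in $\R_N$, and $\deg P=\deg\Lcal$. The formula of \cite[Theorem 1.0.5]{KRY}, in the normalization of \cite[Theorem 1.1]{Yu2}, reads
\[
\frac{\ov\Lcal^{\,2}}{2\deg\Lcal}\equiv-\frac{\zeta'(-1)}{\zeta(-1)}-\frac12\quad\text{in }\R_N .
\]
The curve can be chosen with $N$ prime to any given prime. Logarithms of primes are linearly independent over $\Q$, so $c_g$ has the stated value.
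\end{proof}

The same formula holds for the universal generalized elliptic curve over a modular curve. This is the theorem of Bost and K\"uhn \cite[Theorem 6.1]{Ku}.

\subsection{Hodge--Tate metrics at all primes}
Use Hodge--Tate metrics at the primes $p$ with $p\mid N$ or $p\leq n$, and the model $\Xcal$ at the others. For a curve $C$ in $X$, denote the resulting numbers by $b_{\phi,n}(C)$. Denote the resulting metric on the bundle $E$ over $Z=\mathbb P(P_\phi)$ by $\ov E_n$. By Proposition \ref{prop:euler}(iii), the limit
\begin{equation}\label{eq:limit}
b_{\phi,\infty}(C)=b_{\phi,1}(C)+\sum_{p\nmid N}\sum_{m\geq1}\frac{\log p}{p^{2m}}\,\mathop{\mathrm{avg}}_{\Fr}\deg\big(P_{\Fr^m\circ\phi}|_C\big)
\end{equation}
exists. We record four facts.

\begin{enumerate}[(1)]
\item We have $b_{\phi,n}=b_{\bar\phi,n}$. Indeed, Proposition \ref{prop:euler}(i) lets us take $\Lambda_{\bar\phi}$ dual to $\Lambda_\phi$ under the Weil pairing. The duality in (H1) is then an isometry up to a constant at every place.

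\item By (H1) and Lemma \ref{lem:HT}, the trivial bundle $\det\ov P_\phi\otimes\det\ov Q_\phi$ has zero curvature at all places. On a curve it is therefore of the form $[c]$. For indefinite $\phi$, this gives
\begin{equation}\label{eq:bL}
b_{\phi,n}(C)=\tfrac14(\ov P_\phi-\ov Q_\phi)^2\cdot C=\ov E_n^{\,2}\cdot C-c\deg(E|_C).
\end{equation}
Here $c$ is the height of any point for this trivial bundle, so it does not depend on $C$.

\item For indefinite $\phi$, every measure $c_1(\ov E_n)^2c_1(\ov M_1)\cdots$ on a variety over $X$ vanishes. At infinity this was noted in \S\ref{sec:hodge}. At a prime where we use $\Xcal$, the class $c_1(E)^2$ vanishes in the cohomology of the special fibre, by smooth proper base change. At a Hodge--Tate prime, $\ov E_n$ is semipositive, so for semipositive $\ov M_i$ the measure is positive of total mass zero.

\item Lemma \ref{lem:HT} and Proposition \ref{prop:almostnef}(ii) show that $\ov E_n+\frac1n\ov H$ is semipositive for large $n$. Moreover,
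\[
\dist(\ov E_n,\ov E_1)\leq\sum_{p\leq n}\frac{\log p}{p-1}=O(\log n).
\]
\end{enumerate}

If $B$ is a division algebra, (4) and Proposition \ref{prop:almostnef}(i) give hypotheses (a)--(c) of Proposition \ref{prop:index} on any surface $S$ mapping to $Z$. We only have to take for $\ov H$ a bundle on $S$ that dominates the pull-back of the given one. In the split case, the archimedean metrics must first be truncated.

\begin{lemma}\label{lem:truncate}
Let $\phi$ be indefinite, and let $S\to X$ be a map from a smooth projective surface on which $E$ is not numerically trivial. Assume that the preimage of $D$ is a normal crossings divisor, possibly empty. Then $\ov E_n^{\,2}\ov U\to0$ for every hermitian line bundle $\ov U$ on $S$ with $E\cdot U=0$.
\end{lemma}

\begin{proof}
Only the split case remains. At an archimedean place, write the Hodge metric on $E$ as $\|\cdot\|_0e^{-u}$, with $\|\cdot\|_0$ smooth and $u\leq0$. Then $u=-\frac12\log(-\log\|s_D\|)+O(1)$, where $s_D$ is an equation of the boundary. So $\int_Se^{-2nu}\leq c^nn!$, where $c$ denotes varying constants independent of $n$.

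Enlarge $\ov H$ once and for all. For any $x\in S(\C)$, cut off a local frame of $nE+H$ at $x$, and apply H\"ormander's estimate with the weight $e^{-2nu}|z-x|^{-4}$. This gives a section $s$ with $\|s(x)\|_0=1$ and $\int\|s\|_0^2e^{-2nu}\leq c^nn!$. By the mean value inequality, $\sup\|s\|_0^2\leq c^nn!$. Hence the continuous function
\[
w_n(x)=\tfrac1n\log\sup\big\{\|s(x)\|_0:\ s\in H^0(nE+H),\ \sup\|s\|_0\leq1\big\}
\]
satisfies $-O(\log n)\leq w_n\leq0$. It defines a semipositive metric on $E+\frac1nH$.

Replace $u$ by $u_n=\max(u,w_n-\log n)$ at every archimedean place, and call the result $\ov E_n'$. This satisfies the hypotheses of Proposition \ref{prop:index}, so $(\ov E_n')^2\ov U\to0$.

Let $\Omega_n$ and $\Omega$ be the curvature currents of $E$ for $u_n$ and $u$. Choose a K\"ahler form $\omega$ dominating $\pm c_1(\ov U)$ and all the $-\Omega_n$. The contribution of our place to $(\ov E_n')^2\ov U-\ov E_n^{\,2}\ov U$ is
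\[
\int(u_n-u)(\Omega_n+\Omega)\wedge c_1(\ov U).
\]
The forms $du$ and $\Omega$ have Poincar\'e growth. So $u$ has finite energy, and integration by parts gives $\int(u_n-u)(\Omega_n-\Omega)\wedge\omega\leq0$. The contribution is therefore at most
\[
\int(u_n-u)(\Omega_n+\Omega+2\omega)\wedge\omega\ \leq\ 2\int_{u<-\log n}|u|\,(\Omega+\omega)\wedge\omega
\]
in absolute value. This tends to zero, since $|u|$ is integrable against forms of Poincar\'e growth.
\end{proof}

\begin{proposition}\label{prop:proportional}
For all $\phi$ and all curves $C$ in $X$,
\[
b_{\phi,\infty}(C)=\kappa\deg(P_\phi|_C),\qquad\text{where }\kappa=\tfrac12-\gamma-\log2\pi .
\]
\end{proposition}

\begin{proof}
First let $\phi$ be definite. By (1) we may assume that $P_\phi$ has rank two. Let $S$ be the ruled surface $\mathbb P(P_\phi)$ over the normalization of $C$. On $S$, the tautological exact sequence gives
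\[
\ac_2(\ov P_\phi)=\ov E_n\big(\ac_1(\ov P_\phi)-\ov E_n\big)+a(\widetilde c_2),
\]
for a Bott--Chern form $\widetilde c_2$. By (H2), both $\widetilde c_2$ and $c_1(\ov E_n)$ are locally pulled back from $\mathbb P^1$, so their product vanishes. Multiplying by $\ov E_n$ and using (2), we get $b_{\phi,n}(C)=-\ac_2(\ov P_\phi)\cdot C=\ov E_n^{\,3}$. This tends to zero by Proposition \ref{prop:index}, and $\deg(P_\phi|_C)=0$, as required.

Now let $\phi$ be indefinite, and fix a curve $C_0$ with $E\cdot C_0>0$. If $r\geq2$, an irreducible surface in $X$ contains both $C$ and $C_0$. Let $S$ be an alteration of it as in Lemma \ref{lem:truncate}, and choose curves $C'$ and $C_0'$ on $S$ dominating $C$ and $C_0$. The divisor
\[
U=(E\cdot C_0')\,C'-(E\cdot C')\,C_0'
\]
satisfies $E\cdot U=0$. Give $\Ocal(U)$ any hermitian structure. By \eqref{eq:induction}, (3) and \eqref{eq:bL}, we have $\ov E_n^{\,2}\ov U=b_{\phi,n}(U)$. Lemma \ref{lem:truncate} gives $b_{\phi,\infty}(U)=0$. Hence
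\[
b_{\phi,\infty}(C)=\kappa_\phi\deg(P_\phi|_C),
\]
with $\kappa_\phi$ independent of $C$. For $r=1$ this statement is trivial.

It remains to find $\kappa_\phi$. The functional equation of $\zeta$ gives
\begin{equation}\label{eq:kappa}
-\frac{\zeta'(-1)}{\zeta(-1)}-\frac12+\sum_p\frac{\log p}{p^2-1}=\kappa .
\end{equation}
If $B$ is a division algebra, Propositions \ref{prop:trivial} and \ref{prop:euler}(ii) now show that $\sum_\phi b_{\phi,\infty}(C)=\kappa\deg(P|_C)$. By (1), $\kappa_\phi$ depends only on $\sigma=\phi|_F$. So $\sum_\sigma(\kappa_\sigma-\kappa)\Lcal_\sigma$ has degree zero on every curve, and numerical independence gives $\kappa_\sigma=\kappa$.

If $B=M_2(F)$, take for $C$ the diagonal modular curve, over which $A=A_0\otimes\Ocal_F$ for the universal elliptic curve $A_0$. There $\ov P_\phi\oplus\ov Q_\phi$ is the corresponding bundle for $A_0$, up to constant factors in the metrics. The formula of Bost and K\"uhn, Proposition \ref{prop:euler}(ii) and \eqref{eq:kappa} again give $\kappa_\phi=\kappa$.
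\end{proof}

\subsection{Conclusion}\label{sec:conclusion}

\begin{proof}[Proof of Theorem \ref{thm:main}]
On a curve, $\deg P_\psi=\frac12\deg\Lcal_\tau$ if $\psi|_F=\tau\in\Sigma$, and $\deg P_\psi=0$ if $\psi$ is definite. By \eqref{eq:bL}, \eqref{eq:limit} and Proposition \ref{prop:proportional},
\[
\ov\Lcal_\sigma^{\,2}\cdot C=4b_{\phi,1}(C)=2\kappa\deg\Lcal_\sigma-2\sum_{\tau\in\Sigma}\sum_{p\nmid N}\sum_{m\geq1}\frac{\log p}{p^{2m}}\,f_{\sigma\tau}(\Fr_p^m)\deg\Lcal_\tau .
\]
Here $f_{\sigma\tau}(h)$ is the proportion of conjugates of $h$ that carry $\sigma$ to $\tau$. By orthogonality of characters,
\[
f_{\sigma\tau}=\sum_\chi\Big(\frac1{|\mathfrak G|}\sum_{g\sigma=\tau}\ov{\chi(g)}\Big)\chi,
\]
so the sum over primes is the second term of \eqref{eq:c}. Passing from $2\,\mathrm{Im}\,z_\sigma$ to $4\pi\,\mathrm{Im}\,z_\sigma$ subtracts $2\log(2\pi)\deg\Lcal_\sigma$. This proves \eqref{eq:curve}.

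For $m\geq2$, choose a rational section of $M_1$ on $Y$ whose divisor has no component in $D$, and apply \eqref{eq:induction}. The integrals vanish by (2) and (3), and we conclude by induction on $m$.
\end{proof}

\section{The arithmetic Todd class and comparison with curves}

We finish by deducing the statements about the Todd class and about arithmetic volumes of curves.

\subsection{The Todd class}

\begin{proof}[Proof of Theorem \ref{thm:todd}]
Put $\ell_\sigma=\sum_\tau c(\sigma,\tau)\Lcal_\tau$. In any intersection number, Theorem \ref{thm:main} replaces $x_\sigma^2$ by $\ell_\sigma$ and the other factors by their geometric classes. Since $\Lcal_\tau^2=0$, monomials divisible by some $x_\sigma^2x_\tau^2$ contribute nothing, whether or not $\sigma=\tau$.

(i) We have $x/(e^x-1)=1-x/2+x^2/12+O(x^4)$. Let $V_X$ be the degree of $\prod_\tau\Lcal_\tau$. Then $\mathrm{td}_r\cdot X=(-\frac12)^rV_X$, and
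\[
\atd_{r+1}\cdot X=\frac1{12}\Big(-\frac12\Big)^{r-1}\sum_\sigma x_\sigma^2\prod_{\tau\neq\sigma}x_\tau\cdot X=\frac1{12}\Big(-\frac12\Big)^{r-1}V_X\sum_\sigma c(\sigma,\sigma).
\]
Finally, $d\,f_{\sigma\sigma}$ is the permutation character on the embeddings of $F$, whose $L$-function is $\zeta_F$. So $c(\sigma,\sigma)$ is the bracket in (i).

(ii) Take $N$ as in \S\ref{sec:models}, divisible by $N_0$. Intersect $x_\sigma^2$ with an arithmetic cycle on $\Xcal$ of complementary dimension. By (3), the Green current and the vertical components contribute zero. The horizontal components are computed in $\R_N$ by \eqref{eq:curve}. Since $a(\eta)$ has degree $\frac12\int\eta$, we obtain
\begin{equation}\label{eq:class}
x_\sigma^2\equiv2\,a\Big(\sum_\tau c(\sigma,\tau)\,c_1(\ov\Lcal_\tau)\Big)
\end{equation}
numerically, with values in $\R_N$.

The canonical bundle of $\Xcal$ is numerically equivalent to $\det P$, hence relatively ample. So $\Xcal$ is the Proj of its canonical ring, which is a birational invariant of smooth proper models. In particular it does not depend on the auxiliary data. For any $p\nmid N_0$ these data can be chosen with $p\nmid N$, and changing $N$ changes $c(\sigma,\tau)$ only by rational multiples of the logarithms of the primes concerned. Hence \eqref{eq:class} holds with values in $\R_{N_0}$. Part (ii) follows from
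\[
\frac x{e^x-1}=e^{-x/2}\Big(1-\frac{x^2}{24}+O(x^4)\Big).\qedhere
\]
\end{proof}

As a check, let $d=r=2$ and $\Sigma=\{\sigma,\tau\}$. Then $\ac_1(\ov\Omega)^3/c_1(\Omega)^2=3c(\sigma,\sigma)+c(\sigma,\tau)$, which in $\R_{2N}$ equals
\[
3-6\gamma-12\log\pi+2\frac{\zeta_F'(2)}{\zeta_F(2)}+2\frac{\zeta'(2)}{\zeta(2)}.
\]
This is H\"ormann's formula, in the form given in \cite[\S5]{FS}.

\subsection{Curves with a modular embedding}
Let $C\to X$ be a non-constant map from a smooth projective curve, with image not in $D$. Let $D_C$ be the reduced preimage of $D$. Suppose that $\Lcal_\sigma|_C\to\Omega_C(\log D_C)$ is an isomorphism. Such curves are the Kobayashi geodesics; they include Shimura curves and finite covers of Teichm\"uller curves. Their Lyapunov exponents are $\lambda_\tau=\deg(\Lcal_\tau|_C)/\deg(\Lcal_\sigma|_C)$; see \cite{BM}.

\begin{corollary}\label{cor:geodesic}
Give $\Omega_C(\log D_C)$ any integral model, and the hyperbolic metric $\|dz\|=4\pi\,\mathrm{Im}\,z$ at every archimedean place. Then
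\[
\frac{\ov{\Omega_C(\log D_C)}^{\,2}}{\deg\Omega_C(\log D_C)}\equiv\sum_{\tau\in\Sigma}c(\sigma,\tau)\,\lambda_\tau\quad\text{in }\R\Big/\sum_p\Q\log p .
\]
\end{corollary}

\begin{proof}
At every archimedean place, the isomorphism transports the metric of $\Lcal_\sigma$ to a complete metric of constant curvature on $C\setminus D_C$. This is the hyperbolic metric. Changing the model changes the left side by rational multiples of logarithms of primes. Now apply \eqref{eq:curve}.
\end{proof}

For $F$ quadratic, with character $\chi_F$, and exponents $1$ and $\lambda$, the right side is
\[
1-2\gamma-4\log\pi+(1+\lambda)\frac{\zeta'(2)}{\zeta(2)}+(1-\lambda)\frac{L'(2,\chi_F)}{L(2,\chi_F)}.
\]
The value $\lambda=0$ gives the Shimura curves of \cite{FS}, and $\lambda=1$ gives those over $\Q$. Teichm\"uller curves generated by a genus two form with a double zero have $\lambda=1/3$. For the triangle group $(2,5,\infty)$, the result agrees with the formula of Andreasson and Berman \cite{AB}.

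\begin{thebibliography}{BKK}
\bibitem[AB]{AB} R. Andreasson, R. J. Berman, \emph{Canonical heights, periods and the Hurwitz zeta function}, arXiv:2406.19785.
\bibitem[BBK]{BBK} J. H. Bruinier, J. I. Burgos Gil, U. K\"uhn, \emph{Borcherds products and arithmetic intersection theory on Hilbert modular surfaces}, Duke Math. J. 139 (2007).
\bibitem[BH]{BH} J. H. Bruinier, B. Howard, \emph{Arithmetic volumes of unitary Shimura varieties}, arXiv:2105.11274.
\bibitem[BK]{BK} J.-M. Bismut, K. K\"ohler, \emph{Higher analytic torsion forms for direct images and anomaly formulas}, J. Algebraic Geom. 1 (1992).
\bibitem[BKK]{BKK} J. I. Burgos Gil, J. Kramer, U. K\"uhn, \emph{Cohomological arithmetic Chow rings}, J. Inst. Math. Jussieu 6 (2007).
\bibitem[BM]{BM} I. Bouw, M. M\"oller, \emph{Teichm\"uller curves, triangle groups, and Lyapunov exponents}, Ann. of Math. 172 (2010).
\bibitem[BMS]{BMS} B. Bhatt, M. Morrow, P. Scholze, \emph{Integral $p$-adic Hodge theory}, Publ. Math. IH\'ES 128 (2018).
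\bibitem[Bo]{Bo} J.-B. Bost, \emph{P\'eriodes et isog\'enies des vari\'et\'es ab\'eliennes sur les corps de nombres}, Ast\'erisque 237 (1996).
\bibitem[Co]{Co} P. Colmez, \emph{P\'eriodes des vari\'et\'es ab\'eliennes \`a multiplication complexe}, Ann. of Math. 138 (1993).
\bibitem[CT]{CT} A. Chambert-Loir, A. Thuillier, \emph{Mesures de Mahler et \'equidistribution logarithmique}, Ann. Inst. Fourier 59 (2009).
\bibitem[FS]{FS} G. Freixas i Montplet, S. Sankaran, \emph{Twisted Hilbert modular surfaces, arithmetic intersections and the Jacquet--Langlands correspondence}, arXiv:1610.02315.
\bibitem[Fu]{Fu} W. Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.
\bibitem[GRS]{GRS} H. Gillet, D. R\"ossler, C. Soul\'e, \emph{An arithmetic Riemann--Roch theorem in higher degrees}, Ann. Inst. Fourier 58 (2008).
\bibitem[Guo]{Guo} Z. Guo, \emph{Modular heights of unitary Shimura varieties III: proof of the main theorem}, arXiv:2606.19158.
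\bibitem[Ho]{Ho} F. H\"ormann, \emph{The geometric and arithmetic volume of Shimura varieties of orthogonal type}, CRM Monograph Series 35, 2014.
\bibitem[Ko]{Ko} K. K\"ohler, \emph{A Hirzebruch proportionality principle in Arakelov geometry}, arXiv:math/0105102.
\bibitem[Kot]{Kot} R. Kottwitz, \emph{Points on some Shimura varieties over finite fields}, J. Amer. Math. Soc. 5 (1992).
\bibitem[KRY]{KRY} S. Kudla, M. Rapoport, T. Yang, \emph{Modular forms and special cycles on Shimura curves}, Ann. of Math. Studies 161, 2006.
\bibitem[Ku]{Ku} U. K\"uhn, \emph{Generalized arithmetic intersection numbers}, J. Reine Angew. Math. 534 (2001).
\bibitem[Lau]{Lau} E. Lau, \emph{Dieudonn\'e theory over semiperfect rings and perfectoid rings}, Compos. Math. 154 (2018).
\bibitem[MR]{MR} V. Maillot, D. R\"ossler, \emph{Conjectures on the logarithmic derivatives of Artin $L$-functions II}, arXiv:1808.03068.
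\bibitem[Mu1]{Mu1} D. Mumford, \emph{On the equations defining abelian varieties I}, Invent. Math. 1 (1966).
\bibitem[Mu2]{Mu2} D. Mumford, \emph{Hirzebruch's proportionality theorem in the non-compact case}, Invent. Math. 42 (1977).
\bibitem[PS]{PS} V. Pilloni, B. Stroh, \emph{Cohomologie coh\'erente et repr\'esentations galoisiennes}, Ann. Math. Qu\'ebec 40 (2016).
\bibitem[Ra]{Ra} M. Rapoport, \emph{Compactifications de l'espace de modules de Hilbert--Blumenthal}, Compositio Math. 36 (1978).
\bibitem[SW]{SW} P. Scholze, J. Weinstein, \emph{Berkeley lectures on $p$-adic geometry}, Ann. of Math. Studies 207, 2020.
\bibitem[vdG]{vdG} G. van der Geer, \emph{Cycles on the moduli space of abelian varieties}, in Moduli of curves and abelian varieties, Vieweg, 1999.
\bibitem[Yu1]{Yu1} X. Yuan, \emph{Big line bundles over arithmetic varieties}, Invent. Math. 173 (2008).
\bibitem[Yu2]{Yu2} X. Yuan, \emph{Modular heights of quaternionic Shimura curves}, arXiv:2205.13995.
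\bibitem[Zh]{Zh} S. Zhang, \emph{Small points and adelic metrics}, J. Algebraic Geom. 4 (1995).
\end{thebibliography}

\end{document}
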